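# A BPHZ theorem beyond variance blow-up and under optimal moment conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a convergence theorem for renormalised models which removes two restrictions from the analytic BPHZ theorem of Chandra and Hairer and from its successors. The noise is a rescaled field with finite range of dependence, convolved with a singular kernel.

First, we allow trees whose variance blows up. After the multiplicative renormalisation predicted by Hairer, the BPHZ lift converges in law to an explicit model driven by new white noises. This holds for every complete subcritical rule under a non-resonance condition, and we show that this condition cannot be dropped.

Second, the noise needs only finitely many moments. Up to the endpoint, their number is the one required for the noise itself to converge. More than six moments suffice for KPZ, and more than ten for $\Phi^4_3$.

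## 1 Introduction

In the theory of regularity structures [Hai14, BHZ19, BCCH21], the solution of a subcritical stochastic PDE is a continuous function of a *model*, a finite family of random distributions indexed by trees. The probabilistic part of the theory is to show that the renormalised (BPHZ) models converge as the regularisation is removed.

Chandra and Hairer [CH16] proved this for general rules, under bounds on the cumulants of the noise. Proofs based on a spectral gap inequality were later given in [LOTT24, HS24, BH23], and Duch [Duc21] obtained the corresponding estimates in the flow equation approach. These results have two restrictions in common.

The first is that every tree with at least two noises must have degree greater than $-D/2$, where $D$ is the scaled dimension. This is part of super-regularity in [CH16] and is Assumption 2.31 in [HS24]. It does not follow from subcriticality, and when it fails a variance can diverge.

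Hairer [Hai25] predicted what happens in that case. One multiplies the noise by the power of $\varepsilon$ that brings the worst trees back to degree $-D/2$, or by a power of $|\log\varepsilon|$ at the threshold. Those trees should then become white noises which drive the limit. This mechanism has been established one equation at a time:

- KPZ and fractional SDEs [Hai25, GT25];
- the two-dimensional generalised parabolic Anderson model [GH26];
- the Itô stochastic heat equation [DG26];
- the error equation for KPZ [GHS26].

The three-dimensional version of [GH26] is described in [DG26] as out of reach of existing methods.

The second restriction is that the noise has moments of all orders. For directed polymers, which converge to KPZ, six is known to be the critical number of moments [DZ16]. We know of no comparable result for general singular SPDEs.

We remove both restrictions for noises of the form $\varepsilon^\theta L*\big(\varepsilon^{-D/2}\zeta(\cdot/\varepsilon)\big)$, where $\zeta$ has finite range and $L$ is a self-similar kernel of any order. Theorem 2.4 gives convergence on both sides of the variance threshold under the optimal moment condition. Theorem 2.5 treats the threshold itself for Gaussian $\zeta$. The same proof gives a continuity theorem for a larger class of noises (Theorem 2.2).

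The scope of these results is limited in three ways. Our classes of noises contain neither the cumulant class of [CH16] nor the spectral gap class. We prove convergence of models and do not discuss the passage to solutions. Finally, cancellations can make some of the new white noises vanish, as they do in [Hai25].

The proof uses a discrete version of Polchinski's flow [Pol84], which was brought to stochastic PDEs in [Kup16, Duc21] and compared with BPHZ renormalisation in [BM25]. Duch estimates the flow through its cumulants. We use instead the fact that the step of the flow at scale $2^{-m}$ has range of dependence $O(2^{-m})$, so that Rosenthal's inequality applies to it. This way of exploiting finite range is familiar from stochastic homogenisation [AKM19]. Degrees that depend on an integrability exponent also appear in [BH23], and identifying limits by a uniqueness statement is in the spirit of [Tem25]. The limits we find generalise the "pure area" model of [GH26].

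Section 2 states the results. Section 3 expresses the model as a continuous function of the flow. Section 4 contains the stochastic estimates, and Section 5 proves the theorems and their sharpness.

## 2 Setting, preliminary definitions, and the main theorems

### 2.1 Trees, degrees and kernels

Fix a scaling $\mathfrak s$ on $\mathbb R^d$ with positive integer entries, and let $D=\sum_i\mathfrak s_i$. We write
$$|x|=\max_i|x_i|^{1/\mathfrak s_i},\qquad \lambda x=(\lambda^{\mathfrak s_i}x_i)_i,\qquad |k|=\sum_i\mathfrak s_ik_i,\qquad \varphi^\lambda_x(y)=\lambda^{-D}\varphi(\lambda^{-1}(y-x)).$$
There are finitely many kernel types $t$, with orders $\beta_t>0$, and finitely many noise types $l$, with regularities $\alpha_l\in\mathbb R$.

A *tree* $T$ has a finite vertex set $V(T)$, a root $\rho$, and two kinds of edges.

- A kernel edge $e$ joins a vertex $e_-$ to a child $e_+$. It has a label $(t,k)$ and degree $|e|=\beta_t-|k|$.
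- A noise edge $e$ is attached to a single vertex $e_-$. It has a label $(l,k)$ and degree $|e|=\alpha_l-|k|$.

We set $|T|=\sum_e|e|$ and write $\sharp T$ for the number of noise edges. The tree is *composite* if $\sharp T\ge2$. A *subtree* consists of a connected set of vertices, the kernel edges between them, and any subset of the noise edges attached to them. A decorated tree $\tau=(T,\mathfrak n)$ also carries a monomial $X^{\mathfrak n_v}$ at each vertex.

The topology on models uses a second degree $|\cdot|_*$, in which each $\alpha_l$ is replaced by some $\alpha^*_l<\alpha_l\wedge0$. Consider the reduced regularity structure [BHZ19] of a rule that is complete and subcritical for $|\cdot|_*$. Fix a finite set of basis vectors that spans a sector, contains the noises, and is closed under taking branches. Let $\mathcal S$ be the set of all their undecorated subtrees. Unless stated otherwise, trees belong to $\mathcal S$. We assume throughout that
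$$|T|_*\notin\mathbb Z\ \text{ if }\sharp T\ge1,\qquad |T|_*>-D\ \text{ if }\sharp T\ge2.\tag{2.1}$$
We write $\mathscr M$ for the completion of the smooth admissible models on this sector. The regularity of the test functions in the model norm may be taken as large as we like without changing the topology [Hai14, Prop. 3.32].

Fix a large integer $\ell$, depending on these data. A *kernel of order* $\beta\in\mathbb R$ is a sum $L=\sum_{m\ge0}L_m$ of smooth functions with the following properties:

- $L_m$ is supported in $\{|x|\le2^{-m}\}$;
- $|\partial^kL_m|\lesssim2^{m(D-\beta+|k|)}$ for every $k$;
- for $m\ge1$, $L_m$ annihilates polynomials of degree at most $\ell$.

Put $L^n=\sum_{m\ge n}L_m$. Taylor's formula gives, for $r$ large,
$$|L^n(f(2^n\,\cdot))|\lesssim2^{-n\beta}\|f\|_{C^r}.\tag{2.2}$$
Each kernel type carries a kernel $K_t$ of order $\beta_t$. As in [Hai14, Ass. 5.4], we require that $K_{t,0}$ also annihilates these polynomials.

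### 2.2 The BPHZ lift

Let $\mathcal K_T$ be the set of multi-indices $k=(k_v)_{v\ne\rho}$ with $|T|+|k|\le0$. Given constants $c(S,k)$, indexed by composite $S$ and $k\in\mathcal K_S$, define distributions on $(\mathbb R^d)^{V(S)}$ by
$$c_S(\varphi)=\sum_{k\in\mathcal K_S}\frac{c(S,k)}{k!}\int(\partial^k\varphi)(y,\dots,y)\,dy .$$
Let $\xi=(\xi_l)$ be smooth. Put $G_e=\partial^kK_t(y_{e_-}-y_{e_+})$ for a kernel edge and $G_e=\partial^k\xi_l(y_{e_-})$ for a noise edge. Set
$$W_T=\sum_F\ \prod_{S\in F}c_S\prod_{e\notin F}G_e,\tag{2.3}$$
where $F$ runs over families of vertex-disjoint composite subtrees of $T$. Each term is well defined. Indeed, in the coordinates given by $y_\rho$ and the differences along edges, it is a tensor product of distributions times a smooth function. Finally, put
$$(\mathbf\Pi\tau)(\varphi)=W_T\Big(\varphi(y_\rho)\prod_vy_v^{\mathfrak n_v}\Big).\tag{2.4}$$
By the Leibniz rule, (2.4) is the canonical lift renormalised by the character $c$ through the extraction–contraction coproduct. Recentering it gives a smooth admissible model $Z(\xi,c)$ [BHZ19, Sec. 6].

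For a translation invariant $U$ supported near the diagonal, define $M_k(U)$ by
$$U\Big(\varphi(y_\rho)\prod_v(y_v-y_\rho)^{k_v}\Big)=M_k(U)\int\varphi .$$
Suppose $\xi$ is stationary and centred, with all moments. The *BPHZ constants* are then determined recursively by
$$M_k(\mathbf EW_T)=0\qquad(T\text{ composite},\ k\in\mathcal K_T),\tag{2.5}$$
and we call the resulting model $Z(\xi)$ the *BPHZ lift*. For the other trees with at least one edge, (2.5) holds automatically. Hence $Z(\xi)$ is the BPHZ model of [BHZ19, CH16] when $\alpha^*$ is close to $\alpha$. For smaller $\alpha^*$ we keep the same constants and only weaken the topology.

We shall use two elementary facts repeatedly. First, lowering some of the $\alpha_l$ by a small $\delta>0$ does not change the sets $\mathcal K_T$, so it does not change the lift. Second, with BPHZ constants, $W_T$ is multilinear in the noises placed on the noise edges of $T$.

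### 2.3 Multiscale noises

A family of random distributions has *range* $h$ if its restrictions to any two sets at distance greater than $h$ are independent. For distributions on $(\mathbb R^d)^{V(T)}$, the restriction refers to the root variable. Fix $\kappa\ge0$ and put
$$w_n(j,p)=2^{n(j\kappa-D/p)_+}.$$

**Definition 2.1.** A *multiscale noise* is a jointly stationary, centred sequence $\xi^n=(\xi^n_l)_l$, $n\ge0$, of random distributions such that, for some $R$ and $r_0$:

1. for $n\ge1$, the family $(\xi^m)_{m\ge n}$ has range $R2^{-n}$;
2. the differences $\xi_n=\xi^n-\xi^{n+1}$ are smooth;
3. for all $p\in[1,\infty)$, all $k$, and all $\varphi$ supported in the unit ball with $\|\varphi\|_{C^{r_0}}\le1$,
$$\|\xi_l^n(\varphi_0^{2^{-n}})\|_{L^p}+2^{-n|k|}\|\partial^k\xi_{l,n}(0)\|_{L^p}\le A_{p,k}\,2^{-n\alpha_l}w_n(1,p).\tag{2.6}$$

The noise itself is $\xi=\xi^0$. It is *smooth* if $\xi^n=0$ for large $n$. A family of multiscale noises is *bounded* if $R$, $r_0$ and $A_{p,k}$ can be chosen uniformly.

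For instance, if $\eta$ is a white noise and $L$ has order $\beta$, then $\xi^n=L^n*\eta$ is a multiscale noise with $\alpha=\beta-D/2$ and $\kappa=0$. A centred Lévy white noise with all moments gives the same conclusion with $\kappa=D/2$.

**Theorem 2.2.** *Suppose that $\alpha^*_l<\alpha_l-\kappa$ for all $l$ and that $|T|>-D/2$ for every composite $T$. Then the BPHZ lift extends from smooth multiscale noises to all multiscale noises, with the following properties.*

- *$Z(\xi)$ depends only on $\xi^0$, and its norm on compact sets has moments of all orders.*
- *If $(\xi^{(j)})$ is bounded and $\xi^{(j)}\to\xi$ in law as distributions, then $Z(\xi^{(j)})\to Z(\xi)$ in law in $\mathscr M$. The same holds for convergence in probability.*

The threshold $-D/2$ is imposed here only on the degree $|\cdot|$. The degree $|\cdot|_*$ of the regularity structure need only satisfy (2.1).

### 2.4 Main results

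Call a kernel of order $\beta$ *self-similar* if it equals
$$\int_0^1\lambda^{\beta-1}\psi_0^\lambda\,d\lambda+L',$$
where $\psi$ and $L'$ are smooth and supported in the unit ball, and $\psi$ annihilates polynomials of degree at most $\ell$. This covers the Dirac mass and its derivatives, as well as the usual truncations of the heat kernel and of Green's functions. Assume from now on that the $K_t$ are self-similar.

Let $\zeta=(\zeta_l)$ be a smooth, stationary, centred field of finite range. For $q\in[2,\infty)$, we say that $\zeta$ *has $q$ moments* if its $C^r$ norm on the unit ball lies in $L^q$ for every $r$. The value $q=\infty$ stands for all finite moments.

Given self-similar kernels $L_l$ of orders $\beta_l\in\mathbb R$ and exponents $\theta_l\ge0$, set
$$\eta^\varepsilon=\varepsilon^{-D/2}\zeta(\varepsilon^{-1}\,\cdot),\qquad\xi_l^\varepsilon=\varepsilon^{\theta_l}L_l*\eta_l^\varepsilon,\qquad\alpha_l=\beta_l-D/2+\theta_l.\tag{2.7}$$
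A noise type is *damped* if $\theta_l>0$. A composite tree is *critical* if $|T|=-D/2$.

**Assumption 2.3.** Every composite tree has $|T|\ge-D/2$. Moreover, let $S$ be a composite proper subtree of a critical tree. Then $S$ is not critical, and either $S$ has a damped edge or $|S|\notin\{0,-1,-2,\dots\}$.

The first sentence can always be arranged by increasing the $\theta_l$. The rest is a non-resonance condition.

We now describe the limit. Let $(\eta_l,\eta_S)$ be a Gaussian white noise indexed by the noise types $l$ and the critical trees $S$. Let $F$ be a family of vertex-disjoint critical subtrees of $\tau$ which contains all damped edges of $\tau$. Form $\tau/F$ by collapsing each $S\in F$ to a single vertex, multiplying the monomials on it, and attaching a noise edge of a new type $S$, of regularity $-D/2$.

Let $\mathbf\Pi'$ be the BPHZ lift of the noises $\eta_S$ together with $L_l*\eta_l$ for undamped $l$. Its existence is part of the proof. The limit is the admissible model $Z^\infty$ obtained by recentering
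$$\mathbf\Pi^\infty\tau=\sum_F\mathbf\Pi'(\tau/F).\tag{2.8}$$

**Theorem 2.4.** *Let Assumption 2.3 hold, and suppose that every critical tree has a damped edge. Let $\zeta$ have $q$ moments, and suppose that*
$$\alpha^*_l<\alpha_l-D/q\quad\text{for all }l.$$
*Then there are constants $c^\varepsilon$ and a white noise $(\eta_l,\eta_S)$ such that $Z(\xi^\varepsilon,c^\varepsilon)\to Z^\infty$ in law in $\mathscr M$ as $\varepsilon\to0$.*

*If $q=\infty$, the $c^\varepsilon$ are the BPHZ constants of $\xi^\varepsilon$. Otherwise they are those of a truncation of $\xi^\varepsilon$. The covariance of $(\eta_l,\eta_S)$ is identified in Section 5.5.*

**Theorem 2.5.** *Let Assumption 2.3 hold with $\theta_l=0$ for all $l$, and let $\zeta$ be a Gaussian white noise convolved with a compactly supported mollifier. Suppose there is a critical tree, and let $j_*$ be the least value of $\sharp T$ among critical trees.*

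*Then the BPHZ lift of $|\log\varepsilon|^{-1/(2j_*)}\xi^\varepsilon$ converges in law to a model of the form (2.8), in which every noise type counts as damped. Moreover $\eta_S=0$ unless $\sharp S=j_*$.*

**Remark 2.6 (variance blow-up).** Suppose there is one noise, and let $\alpha_v$ be the regularity at which the worst composite tree has degree $-D/2$. For a noise of regularity $\alpha<\alpha_v$, take $\theta=\alpha_v-\alpha$. Theorems 2.4 and 2.5 are then the prediction of [Hai25] at the level of models.

No critical tree contains another if all critical trees have the same number of noises and their kernel edges have positive degree. This covers KPZ, fractional SDEs, and the generalised Anderson model in dimensions two and three. It also covers $\Phi^4_3$ driven by $\varepsilon^{2/3}\partial_{x_1}\eta^\varepsilon$, where the only critical tree is $\mathcal I(\Xi)^3$.

**Remark 2.7 (moments).** Take $L$ to be the Dirac mass and $\theta=0$. If the equation is subcritical for $\alpha^*>\alpha_c$, then Theorem 2.4 requires $q>D/(-\alpha_c-D/2)$. This gives:

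| Equation | $D$ | $\alpha_c$ | Condition |
|---|---|---|---|
| KPZ | 3 | $-2$ | $q>6$ |
| $\Phi^4_3$ | 5 | $-3$ | $q>10$ |
| Anderson, $d=2$ | 2 | $-2$ | $q>2$ |
| Anderson, $d=3$ | 3 | $-2$ | $q>6$ |

Section 5.6 shows that the exponent $D/q$ cannot be improved and that non-resonance cannot be omitted.

## 3 A scale-by-scale formula for the model

This section is deterministic. We fix constants $c$ and a smooth noise with a finite decomposition $\xi=\sum_m\xi_m$, and put $\xi^n=\sum_{m\ge n}\xi_m$.

### 3.1 Cutting edges

Define $G_e^n$ by using $K^n_t$ and $\xi^n$ in place of $K_t$ and $\xi$, and put $G_{e,n}=G_e^n-G_e^{n+1}$. Let $W_T^n$ be given by (2.3) with $G_e^n$ in place of $G_e$ and *the same constants $c$*.

Then $W_T^0=W_T$, and $W^n_T$ is supported within distance $|V(T)|2^{-n}$ of the diagonal. For composite $T$, we have $W_T^n\to c_T$ as $n\to\infty$, because $G^n_e\to0$.

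For a set $C$ of edges, let $T\setminus C$ be the set of components left after deleting the edges in $C$. For $n<n'$,
$$W_T^n=\sum_{C}\ \prod_{e\in C}(G_e^n-G_e^{n'})\prod_{S\in T\setminus C}W_S^{n'}.\tag{3.1}$$
To see this, expand $G_e^n=(G_e^n-G_e^{n'})+G_e^{n'}$ in (2.3). A family $F$ that avoids $C$ is the same as one family in each component of $T\setminus C$, which gives (3.1). In particular,
$$\Delta_T^n:=W_T^n-W_T^{n+1}=\sum_{C\ne\emptyset}\ \prod_{e\in C}G_{e,n}\prod_{S\in T\setminus C}W_S^{n+1}.\tag{3.2}$$
The right-hand side involves only proper subtrees of $T$.

For $\varphi$ on $(\mathbb R^d)^{V(T)}$, put $\varphi_{n,x}(y)=2^{nD}\varphi\big((2^n(y_v-x))_v\big)$. For a distribution $U$ and a smooth function $f$, define
$$[U]_{n,x}=\sup_\varphi|U(\varphi_{n,x})|,\qquad\langle f\rangle_{n,x}=\max_{|k|\le r}\ \sup_{|y-x|\le2^{-n}}2^{-n|k|}|\partial^kf(y)|.$$
The first supremum runs over $\varphi$ that vanish for $|y_\rho|>1$ and satisfy $\|\varphi\|_{C^r}\le1$.

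The integer $r$ in $[\,\cdot\,]$ increases finitely many times in the inductions over trees below, and is finally fixed at its largest value. If $\sharp T=0$, then (2.2) gives $[W^n_T]_{n,x}\lesssim2^{-n|T|}$.

### 3.2 Recentering

For the data $\mathbf W=\big((W_T^n),(\xi_n)\big)$ and $\Lambda\ge1$, put
$$\mathcal N_\Lambda(\mathbf W)=\sup_{n\ge0}\ \sup_{|x|\le\Lambda}\Big(\max_{\sharp T\ge1}2^{n|T|_*}[W_T^n]_{n,x}+\max_{e\text{ noise}}2^{n|e|_*}\langle G_{e,n}\rangle_{n,x}\Big).$$
Let $\mathscr X$ be the completion of the set of all such data under these seminorms.

**Proposition 3.1.** *The map $\mathbf W\mapsto Z(\xi,c)$ is Lipschitz on bounded sets and has polynomial growth. It therefore extends continuously to a map $\mathscr X\to\mathscr M$.*

*Proof.* For a kernel edge $e$ of $\tau$, let $\tau_e$ be the branch rooted at $e_+$ and put $\gamma_e=|e|+|\tau_e|_*$. If $e$ has label $(t,k)$, set
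$$Y_{e,m}=\partial^kK_{t,m}*\Pi_x\tau_e,\qquad P_e(y)=\sum_{|j|<\gamma_e}\frac{(y-x)^j}{j!}\sum_{m\ge0}\partial^jY_{e,m}(x).$$
For a noise edge, put $\gamma_e=|e|_*<0$, $Y_{e,m}=G_{e,m}$ and $P_e=0$. In both cases let
$$h^n_e=\sum_{m<n}Y_{e,m}-P_e .$$
We claim that, for every $n$,
$$(\Pi_x\tau)(\varphi)=\sum_{S\ni\rho}W_S^n\Big(\varphi(y_\rho)\prod_{v\in V(S)}(y_v-x)^{\mathfrak n_v}\prod_{e\in\partial S}h_e^n(y_{e_-})\Big).\tag{3.3}$$
Here $S$ runs over the subtrees containing the root, and $\partial S$ is the set of edges $e\notin S$ with $e_-\in V(S)$.

Recall that $\Pi_x=\mathbf\Pi F_x$, where $F_x$ is multiplicative, fixes the noises, and satisfies
$$F_xX=X-x,\qquad F_x\mathcal I_e(\tau_e)=\mathcal I_e(F_x\tau_e)-P_e(X).$$
Expanding this and using (2.4) gives (3.3) for $n=0$.

For general $n$, apply (3.1) between the levels $0$ and $n$ to each term, and group the terms according to the component $S$ of the root. An edge $e\in\partial S$ either was absent, in which case it contributes $-P_e$, or has been cut. If it has been cut, summing over all configurations above $e$ reconstitutes $\Pi_x\tau_e$, so that $e$ contributes $\sum_{m<n}Y_{e,m}$. This proves (3.3).

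We now show by induction on trees that $|(\Pi_x\tau)(\varphi_x^\lambda)|\lesssim\lambda^{|\tau|_*}$, for test functions supported in any fixed ball. If $\tau_e$ has no noise, then $\Pi_x\tau_e$ is a polynomial and $h^n_e=0$. Otherwise $\gamma_e\notin\mathbb Z$ by (2.1). The induction hypothesis, or the definition of $\mathcal N_\Lambda$ for a noise edge, then gives
$$|\partial^jY_{e,m}(y)|\lesssim2^{-m(\gamma_e-|j|)}\qquad\text{for }|y-x|\lesssim2^{-m}.$$

Let $|y-x|\lesssim2^{-n}$. The contribution of a scale $m<n$ to $\partial^jh^n_e(y)$ is a Taylor remainder. By [Hai14, Prop. A.1], it is bounded by finitely many terms
$$2^{-n(|i|-|j|)}2^{-m(\gamma_e-|i|)}$$
with $|i|>\gamma_e$. The contribution of a scale $m\ge n$ is bounded by the same expression with $|i|<\gamma_e$. Both sums over $m$ are geometric, so
$$|\partial^jh_e^n(y)|\lesssim2^{-n(\gamma_e-|j|)}.$$
Choose $n$ with $2^{-n}\asymp\lambda$. Each term of (3.3) is then $O(2^{-n|\tau|_*})$, as required.

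All these expressions are multilinear, so the same argument bounds differences. Finally, for admissible models the bounds on $\Gamma$ follow from those on $\Pi$, with locally Lipschitz dependence. This is proved by induction on trees, using the multiplicativity of $\Gamma_{xy}$ and the extension theorem [Hai14, Thm 5.14, Lem. 5.21]. ∎

## 4 Summing over scales

For a stationary random distribution $U$, write $\|U\|_{n,p}=\|[U]_{n,0}\|_{L^p}$.

### 4.1 Averaging

**Lemma 4.1.** *Let $U$ be stationary and supported within $O(2^{-n})$ of the diagonal. Then $\|U\|_{n,p}\lesssim\sup_\varphi\|U(\varphi_{n,0})\|_{L^p}$, provided $r$ is sufficiently larger on the left than on the right.*

*Proof.* Multiply $\varphi$ by a fixed cutoff and expand it in a Fourier series. The coefficients decay at a polynomial rate determined by the value of $r$ on the left, uniformly in $\varphi$. Now apply the triangle inequality in $L^p$. ∎

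Similarly, Sobolev embedding and (2.6) give $\|\langle G_{e,n}\rangle_{n,0}\|_{L^p}\lesssim2^{-n|e|}w_n(1,p)$ for noise edges.

**Lemma 4.2.** *Let $U$ be stationary and centred, supported within $O(2^{-m})$ of the diagonal, and of range $O(2^{-m})$. For $n\le m$ and $p\ge1$,*
$$\|U\|_{n,p}\lesssim2^{-(m-n)D/2}\|U\|_{m,2}+2^{-(m-n)D(1-1/p)}\|U\|_{m,p}.$$
*The first term can be omitted if $p\le2$.*

*Proof.* Take a partition of unity at scale $2^{-m}$ in the root variable. It splits $U(\varphi_{n,0})$ into $O(J)$ terms, where $J=2^{(m-n)D}$. Each term has $L^p$ norm $\lesssim J^{-1}\|U\|_{m,p}$. The terms fall into boundedly many classes, each consisting of independent centred variables.

For independent centred $X_1,\dots,X_J$, we have
$$\Big\|\sum X_i\Big\|_{L^p}\lesssim J^{1/2}\max_i\|X_i\|_{L^2}+J^{1/p}\max_i\|X_i\|_{L^p}.$$
For $p\ge2$ this is Rosenthal's inequality. For $p\le2$ the second term suffices, by the von Bahr–Esseen inequality. We conclude with Lemma 4.1. ∎

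### 4.2 The inductive step

Put
$$b_n(T,p)=2^{-n|T|}w_n(\sharp T,p),\qquad\nu_T=\min\{|T|+D/2,\ |T|+D-\kappa\sharp T\}.$$
The bound we aim for is
$$\|W_T^n\|_{n,p}\lesssim b_n(T,p)\qquad(n\ge0,\ 1\le p<\infty).\tag{4.1}$$

**Proposition 4.3.** *Let $\xi$ be a smooth multiscale noise, renormalised with its BPHZ constants. Then (4.1) holds if $\sharp T\le1$.*

*Let $T$ be composite with $|T|-\kappa\sharp T>-D$, and assume (4.1) for its proper subtrees. Then, for $m\ge n$:*

*(a) $\|\Delta_T^m\|_{m,p}\lesssim b_m(T,p)$;*

*(b) $\|\Delta_T^m-\mathbf E\Delta_T^m\|_{n,p}\lesssim2^{-(m-n)\nu_T}b_n(T,p)$;*

*(c) $[\mathbf EW_T^n]_{n,0}\lesssim b_n(T,1)$, provided $|T|\notin\{0,-1,\dots\}$.*

*In particular, (4.1) holds for $T$ if $\nu_T>0$ and $|T|\notin\{0,-1,\dots\}$. All constants are uniform over bounded families.*

*Proof.* If $\sharp T\le1$, then $W_T^n=\prod_eG_e^n$. The case $\sharp T=0$ was treated in Section 3.1. If $\sharp T=1$, integrate out all variables except the one carrying the noise. By (2.2), this leaves $\xi_l^n$ tested against $2^{-n(|T|-\alpha_l)}$ times a test function at scale $2^{-n}$. Then (2.6) and Lemma 4.1 give (4.1).

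*Proof of (a).* Consider one term of (3.2). Each kernel edge in $C$ equals $2^{mD}2^{-m|e|}$ times a function with bounded derivatives at scale $2^{-m}$. It also creates one new component, whose test function absorbs the factor $2^{mD}$.

A tensor product of distributions of finite order is bounded by the product of their norms, after increasing $r$. The term is therefore bounded by a finite sum of products
$$\prod_{e\in C\text{ kernel}}2^{-m|e|}\prod_{e\in C\text{ noise}}\langle G_{e,m}\rangle_{m,x_e}\prod_{S\in T\setminus C}[W_S^{m+1}]_{m+1,x_S}.$$
Apply Hölder's inequality, placing a factor with $j\ge1$ noises in $L^{p\sharp T/j}$. Since
$$w_m(j,p\sharp T/j)=w_m(\sharp T,p)^{j/\sharp T},$$
the weights multiply to $w_m(\sharp T,p)$. This proves (a).

*Proof of (b).* The case $m=n$ follows from (a). Otherwise $m\ge1$, so $\Delta_T^m$ has range $O(2^{-m})$ and Lemma 4.2 applies. Put $h=\kappa\sharp T$. The two terms of that lemma are bounded by $b_n(T,p)2^{-(m-n)\nu}$, with
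$$\nu=|T|+\tfrac D2-(h-\tfrac D2)_+\qquad\text{and}\qquad\nu=|T|+D-\tfrac Dp-(h-\tfrac Dp)_+$$
respectively.

For $p\ge2$, both exponents are at least $\nu_T$. For $p<2$ and $h\ge D/p$, only the second term is needed, and its exponent is $|T|+D-h\ge\nu_T$. In the remaining case, increase $p$ to $\min(2,D/h)$, which does not change $b_n(T,p)$.

*Proof of (c).* Split a test function as $\varphi=\mathsf T\varphi+\mathsf R\varphi$, where
$$\mathsf T\varphi(y)=\sum_{k\in\mathcal K_T}\frac{(y-y_\rho)^k}{k!}(\partial^k\varphi)(y_\rho,\dots,y_\rho).$$
By (2.5), $\mathbf EW_T^0(\mathsf T\varphi)=0$. Moreover $\mathbf EW_T^m(\mathsf R\varphi)\to c_T(\mathsf R\varphi)=0$ as $m\to\infty$. Therefore
$$\mathbf EW_T^n(\varphi)=\sum_{m\ge n}\mathbf E\Delta_T^m(\mathsf R\varphi)-\sum_{m<n}\mathbf E\Delta_T^m(\mathsf T\varphi).\tag{4.2}$$

Let $\omega$ be the least non-negative integer greater than $-|T|$, and take a test function at scale $2^{-n}$. For $m\ge n$, a partition of unity at scale $2^{-m}$ and Taylor's formula give
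$$|\mathbf E\Delta_T^m(\mathsf R\varphi_{n,0})|\lesssim2^{-(m-n)\omega}b_m(T,1).$$
For $m<n$, we have $|M_k(\mathbf E\Delta^m_T)|\lesssim2^{-m|k|}b_m(T,1)$, and hence
$$|\mathbf E\Delta_T^m(\mathsf T\varphi_{n,0})|\lesssim\sum_{k\in\mathcal K_T}2^{(n-m)|k|}b_m(T,1).$$

If $h\le D$, then $b_m(T,1)=2^{-m|T|}$. Both series are then geometric, because $\omega+|T|>0$ and $|k|+|T|<0$ for $k\in\mathcal K_T$. If $h>D$, then $|T|>h-D>0$. In that case $\mathcal K_T$ is empty, and $b_m(T,1)=2^{-m(|T|+D-h)}$ decreases geometrically. This proves (c).

Finally, $W^m_T$ is deterministic for large $m$, so
$$W_T^n-\mathbf EW_T^n=\sum_{m\ge n}(\Delta_T^m-\mathbf E\Delta_T^m).\tag{4.3}$$
The last assertion follows from (4.3), (b) and (c). ∎

### 4.3 Compactness and uniqueness

A *flow* over a multiscale noise is a family $(W_T^n)$, jointly stationary with the noise, such that:

- $W_T^n$ is supported within $O(2^{-n})$ of the diagonal, and $(W^n_T)_T$ has range $O(2^{-n})$ for $n\ge1$;
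- $W_T^n=\prod_eG_e^n$ if $\sharp T\le1$;
- the recursion (3.2), the normalisation (2.5) and the bounds (4.1) hold.

**Lemma 4.4.** *Suppose $\alpha_l^*<\alpha_l-\kappa$ for all $l$. Consider a bounded family of multiscale noises, with flows in $\mathscr X$ that satisfy the above conditions uniformly. Then each $\mathcal N_\Lambda$ has bounded moments of all orders, and the laws are tight in $\mathscr X$. Every limit point is a flow over a multiscale noise.*

*Proof.* Cover a ball by $O(2^{nD})$ balls of radius $2^{-n}$. This gives
$$\Big\|\sup_{|x|\le\Lambda}[W_T^n]_{n,x}\Big\|_{L^p}\lesssim2^{nD/p}\,2^{-n(|T|-\kappa\sharp T)}.$$
If $\sharp T\ge1$ and $p$ is large, the right-hand side is at most $2^{-n(|T|_*+\delta)}$ for some $\delta>0$. The same argument applies to the $G_{e,n}$.

This spare exponent, one spare derivative and the Arzelà–Ascoli theorem give tightness. The $\xi_n$ are also tight in $C^\infty$. Supports, independence and the multilinear identities pass to limits in law. The bounds pass by Fatou's lemma, and the conditions on expectations pass by uniform integrability. ∎

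**Lemma 4.5.** *Suppose $|T|-\kappa\sharp T>-D$ for all composite $T$. Then a flow is a measurable function of the multiscale noise and of the fluctuations $W_T^n-\mathbf EW^n_T$ of the composite trees with $\nu_T\le0$. This function depends only on their joint law.*

*Proof.* We argue by induction on $T$. By (3.2), the $\Delta_T^m$ are determined by the noise and the proper subtrees of $T$.

Apply the estimates in the proof of Proposition 4.3(c) to $W^m_T$ in place of $\Delta^m_T$. They show that $\mathbf EW_T^m(\mathsf R\varphi)\to0$, so (4.2) holds and determines $\mathbf EW^n_T$. Likewise, the proof of (b) gives
$$\|W_T^m-\mathbf EW_T^m\|_{n,2}\lesssim2^{-(m-n)\nu_T}b_n(T,2).$$
Hence (4.3) holds in $L^2$ when $\nu_T>0$, and it determines the fluctuation. ∎

## 5 Proofs of the main theorems

### 5.1 Proof of Theorem 2.2

Lower all the $\alpha_l$ slightly, so that the hypotheses still hold and no composite tree has integer degree. By (2.1), every composite tree has $\nu_T>0$. Proposition 4.3 therefore provides a flow over every smooth multiscale noise, with uniform bounds.

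Let $\xi$ be any multiscale noise and let $\varrho$ be a compactly supported mollifier. The sequences
$$n\mapsto\mathbf 1_{n\le N}\,\varrho_0^{2^{-N}}*\xi^n,\qquad N\ge1,$$
form a bounded family of smooth multiscale noises, and they converge to $(\xi^n)$ as $N\to\infty$.

By Lemmas 4.4 and 4.5, their flows converge in law, jointly with $(\xi^n)$, to the unique flow over $(\xi^n)$. The limit is a measurable function of $(\xi^n)$, so the convergence holds in probability.

Define $Z(\xi)$ as the image of this flow under the map of Proposition 3.1. It is the limit of $Z(\varrho_0^{2^{-N}}*\xi^0)$, so it depends only on $\xi^0$. Its moments are finite by Lemma 4.4.

Now let $(\xi^{(j)})$ be bounded and convergent in law. Every limit point of its flows is the unique flow over some multiscale decomposition of $\xi$. Hence $(\xi^{(j)},Z(\xi^{(j)}))\to(\xi,Z(\xi))$ in law. Since $Z(\xi)$ is a measurable function of $\xi$, the convergence holds in probability whenever that of the noises does. ∎

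Apart from the passage to the model, this argument applies to any finite set of trees closed under taking subtrees. With $\kappa=0$, it gives a unique flow as soon as all composite trees have degree greater than $-D/2$.

### 5.2 Truncation

Let $\kappa=D/q\le D/2$, and choose $N$ with $2^{-N-1}<\varepsilon\le2^{-N}$. If $q=\infty$, put $\zeta^\varepsilon=\zeta$. Otherwise choose $a_r>0$ so small that
$$H(y)=\sum_ra_r\|\zeta\|_{C^r(B(y,2))}$$
lies in $L^q$, and set
$$\zeta^\varepsilon=\zeta\cdot\big(\varrho*\mathbf 1_{\{H\le\varepsilon^{-\kappa}\}}\big)-m_\varepsilon .$$
Here $\varrho$ is a mollifier supported in the unit ball, and the constant $m_\varepsilon$ makes $\zeta^\varepsilon$ centred.

The field $\zeta^\varepsilon$ is smooth and stationary, and its range is bounded uniformly in $\varepsilon$. It converges to $\zeta$ in $L^q(C^r_{\rm loc})$. Each of its derivatives is $O(\varepsilon^{-\kappa})$ and is bounded in $L^q$, so
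$$\|\partial^k\zeta^\varepsilon(0)\|_{L^p}\lesssim w_N(1,p).$$

Since $\kappa q=D$ and $H\in L^q$, the probability that $H$ exceeds $\varepsilon^{-\kappa}$ somewhere in a ball of radius $O(1/\varepsilon)$ tends to $0$. Moreover,
$$\varepsilon^{-D/2}m_\varepsilon=o(\varepsilon^{D/2-\kappa})=o(1).$$
So on any compact set, with probability tending to one, the original and truncated noises differ by a constant that tends to $0$.

Let $c^\varepsilon$ be the BPHZ constants of the truncated noise. Adding a constant to $\xi_0$ changes only the level $n=0$ of $\mathbf W$, and it does so continuously, by (3.2). It therefore suffices to prove Theorem 2.4 for the BPHZ lift of the truncated noise. From now on, $\eta^\varepsilon$ and $\xi^\varepsilon$ are built from $\zeta^\varepsilon$.

**Lemma 5.1.** *If $L$ is a kernel of order $\beta$, then the sequences $n\mapsto\mathbf 1_{n\le N}L^n*\eta^\varepsilon$ form a bounded family of smooth multiscale noises of regularity $\beta-D/2$.*

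*Proof.* We have $\|\eta^\varepsilon\|_{N,p}\lesssim2^{ND/2}w_N(1,p)$. For $p\ge2$, we also have $(\kappa-D/p)_+\le D/2-D/p$. Lemma 4.2 therefore gives
$$\|\eta^\varepsilon\|_{n,p}\lesssim2^{nD/2}w_n(1,p)\qquad(n\le N).$$
This bound and (2.2) imply (2.6). For the last piece $L^N*\eta^\varepsilon$, we use in addition that $\eta^\varepsilon$ is smooth at scale $\varepsilon$. ∎

Suppose there is no critical tree. The central limit theorem for fields of finite range shows that $\eta^\varepsilon$ converges to a white noise, and Theorem 2.4 follows from Theorem 2.2. We therefore assume that critical trees exist. By (2.1), they satisfy $\kappa\sharp T<D/2$.

### 5.3 Bounds on critical trees

We show that, in the setting of either theorem, every critical tree satisfies
$$\|W_T^n-\mathbf EW_T^n\|_{n,p}\lesssim2^{nD/2}w_n(\sharp T,p).\tag{5.1}$$

**The damped case.** Lower $\alpha_l$ by a small $\delta$ for the damped types only, and divide those noises by $\varepsilon^\delta$. By Lemma 5.1, the resulting family is bounded. By Assumption 2.3, Proposition 4.3 applies in full to the proper subtrees $S$ of a critical tree $T$.

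Let $j(S)$ be the number of damped edges of $S$. By multilinearity, and in terms of the original degrees,
$$\|W_S^n\|_{n,p}+\|\Delta^n_S\|_{n,p}\lesssim(\varepsilon2^n)^{\delta j(S)}b_n(S,p).\tag{5.2}$$
For $T$ itself, the lowered degrees give $\nu_T=-\delta j(T)$. Part (b) of the proposition then reads
$$\|\Delta_T^m-\mathbf E\Delta_T^m\|_{n,p}\lesssim(\varepsilon2^m)^{\delta j(T)}2^{nD/2}w_n(\sharp T,p).\tag{5.3}$$
The left-hand side vanishes for $m>N$, and $j(T)\ge1$. Summing over $m$ gives (5.1).

**The logarithmic case.** Here $\kappa=0$. We first omit the logarithmic prefactor. By Assumption 2.3, the bound (4.1) holds at the exact degrees for proper subtrees of critical trees. Hence (5.2) and (5.3) hold with $\delta=0$.

**Lemma 5.2.** *There is $\delta>0$ such that, for critical $T,T'$ and $n\le m\le m'\le N$,*
$$\big|\operatorname{Cov}\big(\Delta_T^m(\varphi_{n,0}),\Delta_{T'}^{m'}(\varphi'_{n,0})\big)\big|\lesssim2^{nD}2^{-\delta(m'-m)}.$$

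*Proof.* We may assume $m'\ge m+2$. We drop the type index and put $j=\lceil(m+m')/2\rceil$. Write $\xi^\varepsilon=X+X'$, where
$$X=\sum_{i<j}L_i*\eta^\varepsilon,\qquad X'=L^j*\eta^\varepsilon .$$
The kernel $2^{j\delta}L^j$ has order $\beta-\delta$, uniformly in $j$. Expand $\Delta^m_T$ multilinearly, treating $X'$ as a separate type. Proposition 4.3(a) and Lemma 4.2 show that the terms containing $X'$ have fluctuation $O(2^{nD/2}2^{-\delta(j-m)})$. We may therefore replace $\Delta_T^m[\xi^\varepsilon]$ by $\Delta^m_T[X]$.

Since $\psi$ has vanishing moments, we can write $L_i=\sum_{a=1}^d\partial_aB_{i,a}$ for $i\ge1$. Here the $B_{i,a}$ are the pieces of a kernel of order $\beta+\mathfrak s_a$, with a slightly smaller value of $\ell$.

Let $\eta_1,\eta_2,\eta_a',\eta_a''$ be independent copies of $\eta^\varepsilon$. Put $z_a=(\eta_a'+\sqrt{-1}\,\eta''_a)/\sqrt2$ and $J=(j+m')/2$. Define complex noises with pieces
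$$\hat X_i=\mathbf 1_{i<j}\Big(L_i*\eta_1+\sum_a2^{-J\mathfrak s_a}\partial_aL_i*z_a\Big),\qquad\hat Y_i=L_i*\eta_2-\mathbf 1_{i\ge m'}\sum_a2^{J\mathfrak s_a}B_{i,a}*\bar z_a .$$
The bilinear covariance of $z_a$ with itself vanishes, while that of $z_a$ with $\bar z_a$ is the covariance of $\eta^\varepsilon$. Consequently:

- $\hat X$ and $\hat Y$ have the same bilinear covariances as $X$ and $\xi^\varepsilon$ respectively, and so the same BPHZ constants;
- for $i<j$ and $i'\ge m'$, the covariance of $\hat X_i$ with $\hat Y_{i'}$ equals that of $L_i*\eta^\varepsilon$ with $L_{i'}*\eta^\varepsilon$.

The random variable $\Delta^{m'}_{T'}$ is a polynomial in the pieces with $i'\ge m'$. By Wick's formula, the covariance we want equals the bilinear covariance of $\Delta^m_T[\hat X]$ and $\Delta^{m'}_{T'}[\hat Y]$.

Expand both multilinearly. The two terms containing no $z_a$ or $\bar z_a$ are independent. The kernels multiplying $z_a$ and $\bar z_a$ have order $\beta$, with constants $O(2^{-(m'-j)/2})$. By Proposition 4.3(b) and the Cauchy–Schwarz inequality, every other pair of terms contributes $O(2^{nD}2^{-(m'-j)/2})$. ∎

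By Lemma 5.2 and (4.3), $W_T^n(\varphi_{n,0})$ has variance $O(N2^{nD})$. It is a polynomial of degree $\sharp T$ in a Gaussian field, so all its centred moments are comparable. Restoring the prefactor multiplies it by $O(N^{-\sharp T/(2j_*)})\le O(N^{-1/2})$. Lemma 4.1 then gives (5.1).

**Conclusion in both cases.** Lower all the $\alpha_l$ by a small $\delta$. The non-critical composite trees still have $\nu_T>0$. We apply Proposition 4.3 inductively, using (5.1) in place of part (b) at critical trees. This gives (4.1) for all trees at the lowered degrees, uniformly in $\varepsilon$. By Lemma 4.4, the flows are tight.

### 5.4 Identification of the limit points

Take a limit point of the flows, jointly with $\eta^\varepsilon$, and call it $(W,\eta)$. In the logarithmic case, all types count as damped from now on.

**The new white noises.** The damped noises vanish in the limit. So does $W_S^n$ whenever $S$ is a proper subtree of a critical tree and has a damped edge. This follows from (5.2), or from the prefactor in the logarithmic case.

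If $T$ is critical, every term of (3.2) contains one of these vanishing factors. Hence $\Delta_T^n=0$, so $W^n_T$ does not depend on $n$, and it is centred by (4.2). It follows that $W_T$ is supported on the diagonal, and that the family $(\eta_l,W_T)$ has range $0$. Since $\kappa\sharp T<D/2$, the bound (5.1) gives $\|W_T\|_{n,p}\lesssim2^{nD/2}$ for some $p\in(2,3]$. The same bound holds for $\eta_l$.

Let $\varphi$ vanish on the diagonal. A partition of unity splits $W_T(\varphi)$ into $O(2^{nD})$ locally dependent centred terms, each of $L^2$ norm $O(2^{-n}2^{-nD/2})$. Thus $\|W_T(\varphi)\|_{L^2}\lesssim2^{-n}$ for every $n$, so $W_T(\varphi)=0$. We conclude that $W_T(\varphi)=\eta_T(\varphi|_{\rm diag})$ for some random distribution $\eta_T$ on $\mathbb R^d$.

The same partition writes any finite linear combination of evaluations of $(\eta_l,\eta_T)$ as a sum of centred terms. Their dependency graph has bounded degree, and their $p$-th moments sum to $O(2^{nD(1-p/2)})$, which tends to $0$. By the Lyapunov central limit theorem for dependency graphs [CS04], the linear combination is Gaussian.

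The covariance of $(\eta_l,\eta_T)$ is supported at the origin. The bound $2^{nD/2}$ excludes derivatives of the Dirac mass. Hence $(\eta_l,\eta_T)$ is a white noise, with some covariance matrix $Q$.

**The other trees.** Let $\mathcal S'$ be the set of subtrees of the trees $T/F$ appearing in (2.8). We claim that its composite elements have degree greater than $-D/2$.

Restoring any omitted edges of the new types only lowers the degree. We may therefore consider a composite tree $U/F'$, where $U\in\mathcal S$ and $F'$ contains all damped edges of $U$. Its degree is $|U|$. If $F'=\emptyset$, then $U$ has no damped edge. Otherwise $U$ properly contains a critical tree. In both cases $U$ is not critical, which proves the claim.

By Section 5.1, there is a unique flow $W'$ on $\mathcal S'$ over the multiscale noise whose level $n$ consists of $L_l^n*\eta_l$ for undamped $l$ and of $\eta_S$ for the new types. This defines $\mathbf\Pi'$. Put
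$$\tilde W_T^n(\varphi)=\sum_FW'^{\,n}_{T/F}(\varphi|_F),$$
where $\varphi|_F$ is obtained by identifying the variables within each $S\in F$. Then $\tilde W$ is a flow over the limiting noise, for the following reasons.

- Supports, ranges and bounds are inherited from $W'$, since $|T/F|=|T|$. The formula for $\sharp T\le1$ is immediate.
- The new noises do not depend on $n$, so their edges are never cut in (3.2). The damped noises vanish, so their edges are never cut either. Both sides of (3.2) are therefore sums over the same pairs $(F,C)$, with $C$ disjoint from $F$.
- Restricting a monomial preserves its degree or annihilates it. So (2.5) follows from the same identity for $W'$, or from centring when $\sharp(T/F)=1$.

If $T$ is critical, the only admissible family is $F=\{T\}$, so $\tilde W^n_T=W^n_T$. Lemma 4.5 now gives $W=\tilde W$. By (2.4) and Proposition 3.1, the limiting model is (2.8).

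### 5.5 Convergence of the covariance

It remains to show that $Q$ does not depend on the subsequence. Fix a test function $\varphi$ with $\|\varphi\|_{L^2}=1$. By uniform integrability, $Q$ is a limit point of the covariance matrices $Q^\varepsilon$ of $\big(\eta^\varepsilon_l(\varphi),(\mathbf\Pi^\varepsilon T)(\varphi)\big)$.

These matrices do not depend on how the kernels are decomposed. We may therefore cut the integrals defining the kernels at the scales $\lambda_m=\varepsilon2^{N-m}$, $m\ge1$. All the preceding estimates remain valid. Put $\mu_T^m(\varphi)=\Delta_T^m(\varphi(y_\rho))$. By (4.3),
$$Q^\varepsilon_{TT'}=\sum_{m,m'\le N}\operatorname{Cov}\big(\mu_T^m(\varphi),\mu_{T'}^{m'}(\varphi)\big).\tag{5.4}$$

Given $m$, rescale the flow by setting
$$\hat W_S^i(f)=\lambda_m^{-|S|}\,W_S^{m+i}\big(\lambda_m^{-D}f(\lambda_m^{-1}\,\cdot)\big),\qquad i\ge-m .$$
By self-similarity, $\hat W$ satisfies (3.2) with kernel pieces that do not depend on $\varepsilon$ or $m$ for $i>-m$.

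In the damped case, take $m=N$. The rescaled noise is then obtained by convolving $\zeta^\varepsilon$ with these kernels, so it converges. In the logarithmic case, omit the prefactor and let both $m$ and $N-m$ tend to infinity. The rescaled noise is then obtained from a white noise mollified at scale $2^{m-N}$, and it converges once these white noises are realised on one probability space.

Let $p_0$ be twice the largest value of $\sharp T$ among critical trees. We claim that, for each $i$ and each proper subtree $S$ of a critical tree, $\hat W_S^i$ converges in $\|\cdot\|_{i,p_0/\sharp S}$.

For $\sharp S\le1$ this follows from the convergence of the noise. For composite $S$, the induction hypothesis, (3.2) and Hölder's inequality show that each $\hat\Delta^i_S$ converges. The weights $w$ equal $1$ at these exponents, so (5.2) rescales to
$$\|\hat\Delta_S^i\|_{i,p_0/\sharp S}\lesssim2^{-i(|S|-\delta j(S))},$$
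uniformly in $\varepsilon$. By the proof of Proposition 4.3, the rescaled series (4.2) and (4.3) are then dominated by fixed geometric series. The claim follows by dominated convergence.

Consequently, for critical $T$, the rescaled marginals $\hat\mu^i_T$ converge in $L^2$ to stationary fields of finite range, which we denote by the same symbols. Since $|T|=-D/2$ and $\lambda_m\to0$, it follows that
$$\operatorname{Cov}\big(\mu_T^{m+i}(\varphi),\mu_{T'}^{m+i'}(\varphi)\big)\longrightarrow q^{ii'}_{TT'}:=\int\operatorname{Cov}\big(\hat\mu_T^i(0),\hat\mu_{T'}^{i'}(x)\big)\,dx .$$

In the damped case, (5.3) dominates the terms of (5.4), and so
$$Q_{TT'}=\sum_{i,i'\le0}q^{ii'}_{TT'} .$$
The entries involving $\eta_l$ are treated in the same way, with $\zeta_l$ in place of $\sum_i\hat\mu^i_T$.

In the logarithmic case, Lemma 5.2 shows that (5.4) equals $N\sum_{i\in\mathbb Z}q^{0i}_{TT'}+o(N)$. Restoring the prefactor gives
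$$Q_{TT'}=\frac{\mathbf 1_{\sharp T=\sharp T'=j_*}}{\log2}\sum_{i\in\mathbb Z}q_{TT'}^{0i}.$$
The entries involving $\eta_l$ play no role in this case.

All limit points of the models therefore have the same law. This proves Theorems 2.4 and 2.5. ∎

### 5.6 Sharpness

**Proposition 5.3.** *If $\zeta(\varphi)\notin L^q$ for some test function $\varphi$, then the untruncated family $\eta^\varepsilon$ is not tight in $\mathcal C^{\alpha^*}_{\rm loc}$ for any $\alpha^*>-D/2-D/q$.*

*Proof.* We may assume $\alpha^*=-D/2-D/q'$ with $q<q'<\infty$. The unit ball contains $\asymp\varepsilon^{-D}$ points $x$ at which the variables $\varepsilon^{D/2}\eta^\varepsilon(\varphi_x^\varepsilon)$ are independent copies of $\zeta(\varphi)$.

Tightness would bound their maximum by $C\varepsilon^{-D/q'}$ with probability at least $1/2$. This forces $\mathbf P(|\zeta(\varphi)|>u)\lesssim u^{-q'}$. Hence $\zeta(\varphi)\in L^q$, a contradiction. ∎

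Since the noise is a component of the model, the exponent $D/q$ in Theorem 2.4 is optimal up to the endpoint.

**Proposition 5.4.** *Theorem 2.4 is false if a critical tree is allowed to contain another critical tree.*

*Proof.* Let $d=D=1$, and take four independent mollified Gaussian white noises. Let $L$, $A$ and $J$ be self-similar kernels of orders $-1/2$, $1/2$ and $1/4$, with $L'=0$ and $\hat\psi\ge0$ even and non-zero. Their Fourier transforms are comparable to $|k|^{-\beta}$ at high frequencies. Take $\theta_l=1/4$, so that $\alpha_l=-3/4$, and consider
$$S=A(\Xi_1)A(\Xi_2),\qquad S'=A(\Xi_3)A(\Xi_4),\qquad T=J(S)J(S').$$
These trees come from a triangular system of equations, which is therefore subcritical. All three are critical, and no composite tree has lower degree. The BPHZ constants of their subtrees vanish, because the four noises are independent and centred.

The spectral density of $A*\xi_l^\varepsilon$ is $\gtrsim\varepsilon^{1/2}$ for $1\ll|k|\ll1/\varepsilon$. Hence that of $\mathbf\Pi^\varepsilon S$ is $\gtrsim1$ for $|k|\ll1/\varepsilon$, and that of $J*\mathbf\Pi^\varepsilon S$ is $\gtrsim|k|^{-1/2}$ for $1\ll|k|\ll1/\varepsilon$. The same holds for $S'$.

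Convolving the last two densities shows that the spectral density of $\mathbf\Pi^\varepsilon T$ is $\gtrsim|\log\varepsilon|$ for $|k|\le1$. So $(\mathbf\Pi^\varepsilon T)(\varphi)$ has unbounded variance whenever $\int\varphi\ne0$. It belongs to the fourth Wiener chaos, so it is not tight. ∎
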